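# Diameter and isotopy type of closed saddle surfaces in $\mathbb S^3$ and $\mathbb{RP}^3$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every closed surface immersed in the unit 3-sphere with Gaussian curvature less than 1 passes through two antipodal points. This removes the flatness hypothesis from the recently established diameter conjecture, and implies that all ruled quadrics in the sphere are rigid. We then settle the topological form of Arnold's problem on hyperbolic surfaces: a closed saddle surface embedded in $\mathbb{RP}^3$ is isotopic to a quadric, each of its sides contains a pseudoline, and its contour from any point not on it is connected.

## 0. Introduction

Let $\mathbb S^3$ be the unit sphere of $\mathbb R^4$ and $\mathbb{RP}^3$ its quotient by the antipodal map. A *saddle surface* in either space is a smooth immersion of a closed connected surface whose second fundamental form is nondegenerate and indefinite at every point. By the Gauss equation, this means that the induced metric has curvature $K<1$. The condition is projectively invariant, and in projective geometry such surfaces are called *hyperbolic*. Examples include flat tori, minimal tori and the *ruled quadrics*, that is, the zero sets of quadratic forms of signature $(2,2)$. The Clifford tori are ruled quadrics.

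We consider two problems about the position of these surfaces. The first is whether a saddle surface in $\mathbb S^3$ must have extrinsic diameter $\pi$. For flat tori this is the diameter conjecture, which goes back to [EKW] and was proved only very recently [Ri]. It turns out that flatness plays no role.

**Theorem A.** *The image of every saddle surface in $\mathbb S^3$ contains two antipodal points.*

**Corollary B.**

(a) *A closed Riemannian surface with $K<1$ and diameter less than $\pi$ admits no isometric immersion into $\mathbb S^3$.*

(b) *Every isometric immersion into $\mathbb S^3$ of a ruled quadric $Q\subset\mathbb S^3$ is the restriction to $Q$ of an isometry of $\mathbb S^3$.*

The second problem is due to Arnold [Ar]. He conjectured in 1988 that a saddle surface embedded in $\mathbb{RP}^3$ is placed like a quadric, with a projective line on each side of it. As far as we know, it has not even been decided whether such a surface can be knotted.

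**Definition 0.1** (side, pseudoline, contour). Let $S\subset\mathbb{RP}^3$ be an embedded surface. Its *sides* are the components of its complement. A *pseudoline* is a simple closed curve which lies in a projective plane and is not contractible. The *contour* of $S$ from a point $y$ is
$$C_y=\{p\in S: y\in T_pS\},$$
where $T_pS$ denotes the projective tangent plane.

**Theorem C.** *Let $S$ be a saddle surface embedded in $\mathbb{RP}^3$. Then:*

(a) *$S$ is ambient isotopic to a ruled quadric. In particular, it has two sides, and each is a solid torus whose core is isotopic to a line.*

(b) *Each side contains a pseudoline.*

(c) *For every $y\notin S$, the contour $C_y$ is a single circle.*

*Remark.* We do not prove that the pseudolines in (b) can be taken to be straight. That part of Arnold's conjecture in $\mathbb{RP}^3$ is not decided here.

The following examples show that the hypotheses are needed.

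**Example** (the bound $K<1$ is optimal). In the hemisphere $\{(\rho,w)\in\mathbb S^3\subset\mathbb C^2:\rho>0\}$, take a circle of radius $r$ whose center is at distance $d$ from the pole $(1,0)$, with $r+d<\pi/2$. Rotate it by $(\rho,w)\mapsto(\rho e^{i\theta},w)$. In terms of arc length $s$ on the circle,
$$\rho=\cos r\cos d+\sin r\sin d\cos(s/\sin r).$$
The resulting torus has $K=-\rho''/\rho$, with maximum $\sin d/(\sin r\cos(r-d))$. This equals 1 for $d=r$. For $d>r$ the circle misses its image under $w\mapsto-w$, so the torus has no antipodal points. Thus Theorem A fails if 1 is replaced by any larger constant.

**Example** (saddle surfaces in $\mathbb S^3$ can be knotted). Let
$$X(\theta,\varphi)=\big(e^{i\theta},\ e^{2i\theta/3}+\tfrac23e^{i\varphi}\big)\qquad(\theta\in\mathbb R/6\pi\mathbb Z,\ \varphi\in\mathbb R/2\pi\mathbb Z).$$
Then $X/|X|$ bounds a tube about a trefoil. It is embedded because the three circles over a given $e^{i\theta}$ have centers $\sqrt3>\frac43$ apart. Put $h=\frac23+\cos(\varphi-\frac23\theta)$. The vector $n=(-(h+ih_\theta)e^{i\theta},e^{i\varphi})$ is orthogonal to $X$, $X_\theta$ and $X_\varphi$, and
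$$\langle X_{\varphi\varphi},n\rangle=-\tfrac23,\qquad \langle X_{\theta\varphi},n\rangle=0,\qquad \langle X_{\theta\theta},n\rangle=\tfrac23+\tfrac59\cos(\varphi-\tfrac23\theta)>0.$$
Hence this is a saddle surface, and Theorem C(a) has no analogue in $\mathbb S^3$.

**Example** (dimension four). Regard $\mathbb S^4$ as the set of traceless symmetric $3\times3$ matrices of norm 1. By Cartan [Ca], a regular level set $\{\det=c\}$ with $c\ne0$ is connected and has principal curvatures $\cot(\theta+j\pi/3)$, $j=0,1,2$, for some $\theta\in(0,\pi/3)$ other than $\pi/6$. These are nonzero and not all of one sign. Since $\det$ is odd, the level set has no antipodal points, and it embeds in $\mathbb{RP}^4$. There it bounds the domain $\{|\det|>|c|\}$, which contains no noncontractible loop, hence no line. So both theorems, and Arnold's conjecture itself, fail for hypersurfaces of $\mathbb{RP}^4$. This consequence of Cartan's computation may well have been noticed before.

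### Outline of the proof

The main device resembles one in Saldanha and Zühlke's work on curves of constrained curvature [SZ]. They record the alternation of a function between two extremes by a string of signs. Opposite strings behave like opposite hemispheres, and this produces a map to a sphere, to which degree theory is applied.

We do something similar for functions on a torus. If zero is a regular value of such a function, its essential nodal circles, when there are any, cut the torus into annuli whose signs form an alternating cyclic string. Negating the function replaces the string by its opposite. Keeping track of the position of the string yields an odd map from the space of these functions to a circle.

A saddle surface with image $F\subset\mathbb S^3$ supplies such a function for each $y\notin F\cup-F$, and its nodal set is the contour from $y$. If $F$ and $-F$ were disjoint, the odd map would contradict the Borsuk–Ulam theorem.

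For a surface embedded in $\mathbb{RP}^3$, Theorem A forces every contour to contain an essential circle. As the viewpoint travels alongside the surface, these circles are pushed along with it. This implies that a plane section of each side has homologically nontrivial boundary, and a compressing disc can be extracted from that section.

### Outline of the sections

Sign strings and the odd map are constructed in §1. Theorem A and Corollary B are proved in §2. In §3 we study the contours of an embedded surface and relate them to its plane sections. The proof of Theorem C is completed in §4.

### Related work

Kitagawa [Ki] showed that embedded flat tori in $\mathbb S^3$ are antipodally symmetric. Enomoto, Kitagawa and Weiner [EKW] deduced that Clifford tori are rigid among embeddings. Cases of the diameter conjecture for immersed flat tori were obtained in [KU] and [EKU]. The full conjecture, and with it the rigidity of Clifford tori among immersions, is proved in [Ri]. That is the closest earlier result to Theorem A and Corollary B. This line of work rests on the special structure of flat tori, whose asymptotic curves are all closed. Our argument uses no such structure.

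For minimal tori, Theorem A follows from Frankel's theorem that two closed minimal surfaces in $\mathbb S^3$ intersect. Unknottedness in the minimal case is due to Lawson [La], and Theorem C(c) is dual in form to the two-piece property of Ros [Ro].

Khovanskii and Novikov [KN1] proved that a convex-concave body in $\mathbb{RP}^3$ contains a line. This treats Arnold's conjecture when the sections by a pencil of planes are convex. Affine versions are studied in [KN2]. Theorem C assumes nothing about sections.

The topology of nodal sets has been combined with the Borsuk–Ulam theorem before, notably by Sévennec [Se] to bound multiplicities of eigenvalues. From [SZ] we use the term *sign string*, but no theorem.

## 1. Sign strings of functions on a torus

Let $T$ be an oriented torus with an area form $\omega$ of total area 1. An embedded circle in $T$ either bounds a unique disc or represents a primitive class in $H_1(T;\mathbb Z)$. In the second case it is *essential*, and this class, up to sign, is its *slope*. Disjoint essential circles have the same slope and cut $T$ into annuli.

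Let $\mathcal F$ be the space of $C^1$ functions $\phi\colon T\to\mathbb R$ having 0 as a regular value, with the $C^1$ topology. The components of $\phi^{-1}(0)$ are the *nodal circles* of $\phi$. By the implicit function theorem, they move by a small isotopy when $\phi$ is slightly perturbed. In particular, the number of essential nodal circles and their slope are locally constant on $\mathcal F$.

**Definition 1.1** (block, sign string). Let $\phi\in\mathcal F$. Cut $T$ along the essential nodal circles of $\phi$, and call the pieces *blocks*. If there is no such circle, the only block is $T$.

The discs bounded by the inessential nodal circles lie in the interiors of blocks, and any two of them are nested or disjoint. Removing them from the interior of a block therefore leaves a connected set on which $\phi$ does not vanish. The sign of $\phi$ on this set is the *sign* of the block.

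If there are essential nodal circles, the blocks are cyclically arranged annuli. The cyclic sequence of their signs is the *sign string* of $\phi$.

Since $\phi$ changes sign across each nodal circle, the string alternates and has even length. The function $-\phi$ has the same blocks and the opposite string.

**Definition 1.2** (position). For each slope, fix one of its two primitive classes $\alpha$ and a smooth cycle $c_\alpha$ representing it. If $c$ is a circle of this slope, oriented so as to represent $\alpha$, its *position* is
$$m(c)=\int_\Sigma\omega\in\mathbb R/\mathbb Z,$$
where $\Sigma$ is any integral 2-chain with $\partial\Sigma=c-c_\alpha$.

This is well defined because $\omega$ has integral periods, and it varies continuously with $c$. If $c'-c$ is the boundary of an annulus $A\subset T$, then $m(c')-m(c)$ is the area of $A$ modulo 1.

**Proposition 1.3.** *There exists a continuous map $\Theta\colon\mathcal F\to\mathbb S^1\subset\mathbb C$ such that $\Theta(-\phi)=-\Theta(\phi)$ for all $\phi$.*

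*Proof.* The functions with no essential nodal circle form an open and closed subset of $\mathcal F$, invariant under negation. There, let $\Theta(\phi)=\pm1$ be the sign of the only block.

For any other $\phi$, orient the essential nodal circles as in Definition 1.2. Label them $c_j$ and label the blocks $A_j$, with $j\in\mathbb Z/2k$, so that $\partial A_j=c_j-c_{j-1}$. Define
$$\Psi(\phi)=\sum_{A_j\text{ positive}}m(c_j)\in\mathbb R/\mathbb Z.$$
This does not depend on where the cyclic labeling starts, and it is continuous in $\phi$.

Because the string alternates, $A_{j-1}$ is negative exactly when $A_j$ is positive. Hence $\Psi(-\phi)$ is the sum of the $m(c_{j-1})$ over the same indices $j$, and
$$\Psi(\phi)-\Psi(-\phi)=\sum_{A_j\text{ positive}}\operatorname{area}(A_j)\pmod 1.$$
There are blocks of both signs, so the sum on the right lies strictly between 0 and 1. Thus $\Psi(\phi)\neq\Psi(-\phi)$, and we may set
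$$\Theta(\phi)=\frac{e^{2\pi i\Psi(\phi)}-e^{2\pi i\Psi(-\phi)}}{\big|e^{2\pi i\Psi(\phi)}-e^{2\pi i\Psi(-\phi)}\big|}.\qquad\square$$

## 2. Antipodal points and rigidity

Let $f\colon M\to\mathbb S^3$ be a saddle surface. Passing to the orientable double cover does not change the image, so assume that $f$ has a unit normal field $N\colon M\to\mathbb S^3$. The principal direction of positive curvature is a line field, hence $M$ is a torus. For $y\in\mathbb S^3$, let
$$\phi_y\colon M\to\mathbb R,\qquad\phi_y(p)=\langle y,N(p)\rangle.$$
This function vanishes at $p$ exactly when the great sphere tangent to $f$ at $p$ passes through $y$.

**Lemma 2.1.** *Both $\phi_y$ and $d\phi_y$ vanish at $p$ if and only if $y=\pm f(p)$. For $y=f(p)$, the Hessian of $\phi_y$ at $p$ is the second fundamental form.*

*Proof.* The second fundamental form is nondegenerate, so $dN_p$ and $df_p$ have the same image. The orthogonal complement of this image and $N(p)$ is spanned by $f(p)$. This proves the first assertion. For the second, differentiate $\langle f,\partial_jN\rangle=0$ in local coordinates to get
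$$\langle f,\partial_i\partial_jN\rangle=-\langle\partial_if,\partial_jN\rangle.\qquad\square$$

*Proof of Theorem A.* Let $F=f(M)$ and $Z=F\cup-F$. By Lemma 2.1, $\phi_y\in\mathcal F$ whenever $y\notin Z$. Moreover, $\phi_{-y}=-\phi_y$. Define $G\colon\mathbb S^3\to\mathbb R\times\mathbb C$ by
$$G(y)=\Big(\operatorname{dist}(y,F)-\operatorname{dist}(y,-F),\ \ \operatorname{dist}(y,Z)\,\Theta(\phi_y)\Big),$$
where the second entry is taken to be 0 on $Z$. By Proposition 1.3, $G$ is continuous and odd. By the Borsuk–Ulam theorem it vanishes at some $y$.

The second entry shows that $y\in Z$. The first then shows that $y\in F\cap-F$. $\square$

*Remark.* Only two continuous derivatives of $f$ were used.

*Proof of Corollary B.* An isometric immersion does not increase distances, so (a) is immediate from Theorem A.

For (b), recall that $Q$ carries two families of great circles, its *rulings*, with one of each family through every point. Rulings of different families cross transversally at two antipodal points.

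We first claim that points $p,p'\in Q$ at intrinsic distance at least $\pi$ are antipodal. Take the ruling of the first family through $p$ and the ruling of the second family through $p'$, and let them meet at $\pm r$. Let $a$ and $b$ be the spherical distances from $r$ to $p$ and to $p'$. Following these rulings through $r$ or through $-r$ gives paths from $p$ to $p'$ of lengths $a+b$ and $2\pi-a-b$. Hence $a+b=\pi$, and the first path is minimizing. It therefore has no corner, so $a=0$ or $b=0$. In either case $p'=-p$.

Now let $f\colon Q\to\mathbb S^3$ be an isometric immersion. It is a saddle surface, since $K<1$. By Theorem A and the claim, the set
$$Y=\{p\in Q:f(-p)=-f(p)\}$$
is nonempty.

Let $\ell$ be a ruling through a point $p\in Y$. Each half of $\ell$ between $p$ and $-p$ is mapped to a path of length $\pi$ joining antipodal points, hence to half a great circle. Since $f|_\ell$ is smooth, it parametrizes a great circle by arc length. In particular, $\ell\subset Y$.

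Any two points of $Q$ are joined by a chain of two rulings. Thus $Y=Q$, and all rulings are mapped to great circles. The second fundamental form of $f$ then vanishes in both ruling directions, so it is a multiple of that of $Q$. By the Gauss equation the factor is $\pm1$, and by continuity it is constant. The uniqueness part of the fundamental theorem of surface theory concludes the proof. $\square$

Ruled quadrics have intrinsic diameter exactly $\pi$, by the same argument. Hence the bound on the diameter in (a) is optimal.

## 3. Contours of an embedded saddle surface

From now on, $S$ is a saddle surface embedded in $\mathbb{RP}^3$. Let $\tilde S$ be its preimage in $\mathbb S^3$, and let $x$ be the generator of $H^1(\mathbb{RP}^3;\mathbb Z/2)$.

**Lemma 3.1.** *$S$ is a torus with two sides, and $x|_S\ne0$.*

*Proof.* By §2, $S$ is finitely covered by a torus, so $\chi(S)=0$. Suppose that $[S]\neq0$ in $H_2(\mathbb{RP}^3;\mathbb Z/2)$. Then $[S]$ is dual to $x$, and since $\mathbb{RP}^3$ is orientable, $w_1(S)=x|_S$. This gives
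$$\chi(S)\equiv\langle w_1(S)^2,[S]\rangle=\langle x^3,[\mathbb{RP}^3]\rangle=1\pmod2,$$
a contradiction. Hence $S$ separates and is orientable, so it is a torus with two sides.

If $x|_S=0$, then $\tilde S$ consists of two disjoint surfaces exchanged by the antipodal map. Either of them contradicts Theorem A. $\square$

Orient $S$. A unit normal field on $S$ lifts to a field $N$ on $\tilde S$ with $N(-p)=-N(p)$. We use the same letter for a point of $\mathbb{RP}^3$ and for a representative in $\mathbb S^3$. The preimage of $C_y$ in $\tilde S$ is then the zero set of the odd function $\phi_y$.

**Lemma 3.2.** *For $y\notin S$, the contour $C_y$ is a disjoint union of circles, an odd number of which are essential. The number and slope of the essential ones depend only on the side containing $y$.*

*Proof.* By Lemma 2.1, zero is a regular value of $\phi_y$. So $C_y$ is a union of circles, which move by isotopy as $y$ moves within a side.

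Since $\phi_y$ is odd, a loop in $S$ transverse to $C_y$ meets it an odd number of times exactly when it lifts to a path with antipodal ends. Thus $C_y$ is dual modulo 2 to $x|_S\neq0$. Its essential circles all have one slope, so their number is odd. $\square$

Fix a side $U$, and let $N$ point into it. Let $k$ be the number of essential circles in a contour from $U$, and let $\alpha$ be a primitive class representing their slope.

Choose $\varepsilon\in(0,\pi/2)$ such that $(p,t)\mapsto\cos t\,p+\sin t\,N(p)$ embeds $S\times[0,\varepsilon]$ as a collar of $S$ in $\overline U$. Let $W\subset U$ be the compact manifold obtained by removing the part $t<\varepsilon$ of the collar. Let
$$j\colon S\to\partial W,\qquad j(p)=\cos\varepsilon\,p+\sin\varepsilon\,N(p).$$

The next result transfers information from contours to plane sections.

**Proposition 3.3.** *There exist a plane $P$ transverse to $\partial W$ and an oriented surface $\Sigma$, consisting of components of $P\cap W$, such that*
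$$[\partial\Sigma]=k\,j_*\alpha\quad\text{in }H_1(\partial W;\mathbb Z).$$

*Proof.* By Lemma 2.1, the set of pairs $(y,p)\in W\times S$ with $p\in C_y$ is a compact hypersurface, transverse to every slice $\{y\}\times S$. Let $E$ consist of those pairs for which $p$ lies on an essential circle of $C_y$. It is a union of components of this hypersurface.

Orient all essential circles so that they represent $\alpha$. This coorients them in $S$, and hence coorients $E$ in $W\times S$. Thus $E$ is dual to a class
$$(a,b)\in H^1(W;\mathbb Z)\oplus H^1(S;\mathbb Z)=H^1(W\times S;\mathbb Z).$$
Restricting to a slice $\{y\}\times S$ shows that $b$ is dual to $\pm k\alpha$.

The image of the map $p\mapsto(j(p),p)$ is disjoint from $E$, because $\langle j(p),N(p)\rangle=\sin\varepsilon\ne0$. Therefore
$$j^*a+b=0.\tag{1}$$

Now consider the manifold $\{(y,p)\in\partial W\times S:y\in T_pS\}$. A point $p$ is a regular value of its projection to $S$ exactly when $T_pS$ is transverse to $\partial W$. Choose such a point by Sard's theorem, and set
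$$P=T_pS,\qquad\Sigma=\{y\in W:(y,p)\in E\}.$$
Then $\Sigma$ is a union of components of $P\cap W$. The slice $W\times\{p\}$ is transverse to $E$, since $y\mapsto\langle y,N(p)\rangle$ has nonzero derivative along its zero set. Hence $\Sigma$ is cooriented in $W$, therefore oriented, and it is dual to $a$.

Its boundary is dual to $a|_{\partial W}$. By (1), it represents $\pm k\,j_*\alpha$. Reverse the orientation of $\Sigma$ if necessary. $\square$

**Corollary 3.4.** *The class $j_*\alpha$ has finite order in $H_1(W;\mathbb Z)$ and infinite order in $H_1(W';\mathbb Z)$, where $W'$ is the closure of the complement of $W$. Contours from the two sides of $S$ have different slopes.*

*Proof.* The first assertion follows from Proposition 3.3. Since $H_2(\mathbb{RP}^3;\mathbb Q)=0$, the Mayer–Vietoris map
$$H_1(\partial W;\mathbb Q)\to H_1(W;\mathbb Q)\oplus H_1(W';\mathbb Q)$$
is injective, which gives the second. So the slope of the contours from a given side has finite order in the homology of that side, and infinite order in that of the other. This proves the last assertion. $\square$

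## 4. Topology of the two sides

We use two standard results. First, every smooth sphere in $\mathbb{RP}^3$ bounds a ball. Second, any two tori which divide $\mathbb{RP}^3$ into two solid tori are ambient isotopic; this is a case of Bonahon's theorem for lens spaces [Bo].

**Lemma 4.1.** *$W$ is a solid torus, and its complement contains a pseudoline.*

*Proof.* Let $P$ be as in Proposition 3.3. Since $\partial W$ is two-sided, the circles of $P\cap\partial W$ are two-sided in $P$, so each of them bounds a disc in $P$. Some of them are essential in $\partial W$, and those all have slope $j_*\alpha$. Their number is odd, because $P\cap\partial W$ is dual modulo 2 to $x|_{\partial W}\neq0$.

Choose an essential circle $c$ whose disc in $P$ contains no other essential circle. The remaining circles in this disc bound discs in $\partial W$ disjoint from $c$. Surgery along these, innermost first, produces an embedded disc $D$ with boundary $c$ and with interior disjoint from $\partial W$. By Corollary 3.4, $D$ cannot lie in $W'$. Hence $D\subset W$.

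Cutting $W$ along $D$ leaves a manifold $W_0$ bounded by a sphere, so either $W_0$ or the closure of its complement is a ball. In the second case $\partial W$ would lie in a ball, contrary to $x|_{\partial W}\neq0$. Thus $W_0$ is a ball, and $W$ is a solid torus.

Next, remove from $P$ all the discs bounded by circles of $P\cap\partial W$. What remains is connected and nonorientable, so it contains a pseudoline. It lies either in $W$ or in the complement of $W$.

Suppose that it lies in $W$. Then $P\cap W'$ is contained in the removed discs, hence is orientable. Its boundary is all of $P\cap\partial W$, which represents an odd multiple of $j_*\alpha$ for any choice of orientations. This multiple vanishes in $H_1(W';\mathbb Z)$, contradicting Corollary 3.4. $\square$

To count the components of a contour, we examine what happens when the viewpoint crosses $S$.

Let $q\in S$. By Lemma 2.1, $C_q$ is smooth except for a node at $q$. By the Morse lemma with parameters, for $y$ near $q$ there are coordinates $(u,v)$ on $S$ near $q$, depending smoothly on $y$, in which
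$$\phi_y=uv+\lambda(y).$$
Here $\lambda(y)=0$ exactly when $y\in S$. The derivative of $\lambda$ at $q$ in the direction $N(q)$ is 1, so $\lambda$ has opposite signs on the two sides.

Let $\Gamma$ be the component of $C_q$ containing the node. As $y$ moves off $q$, the other components persist. The component $\Gamma$ keeps its node if $y\in S$. Otherwise it is replaced by one of its two smoothings, according to the side containing $y$.

**Lemma 4.2.** *Each smoothing of $\Gamma$ is a single essential circle. All other components of $C_q$ are inessential.*

*Proof.* The other components appear in contours from both sides. The two slopes differ by Corollary 3.4, so these components are inessential. By Lemma 3.2, each smoothing of $\Gamma$ therefore contains an odd number of essential circles.

A smoothing has at most two components. If one of them had two, exactly one of these would be essential. The other smoothing would be their band sum, an essential circle of the same slope. This contradicts Corollary 3.4. $\square$

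*Proof of Theorem C.*

(a) By Lemma 4.1, applied to each side, $S$ divides $\mathbb{RP}^3$ into two solid tori. A ruled quadric does the same, with lines as cores. Now apply Bonahon's theorem.

(b) Let $U$ and $U'$ be the sides of $S$. Let $S_1\subset U'$ be the surface parallel to $S$ at a small distance $\varepsilon$. It is again an embedded saddle surface, and $\overline U$ is obtained from one of its sides by removing a collar of width $\varepsilon$. Lemma 4.1, applied to $S_1$ with $W=\overline U$, gives a pseudoline in $U'$. The same argument gives one in $U$.

(c) By Lemmas 3.2 and 4.2, the contour from any $y\notin S$ has exactly one essential circle. It remains to exclude inessential ones. Let
$$I=\{(y,p)\in\mathbb{RP}^3\times S: p\in C_y\}.$$
This is a bundle of projective planes over $S$, hence it is connected. Let $O\subset I$ consist of the pairs for which the component of $C_y$ through $p$ is a smooth inessential circle.

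The set $O$ is open, because smooth components persist under small changes of $y$. Its complement is open as well. Indeed, smooth essential components persist, and by Lemma 4.2 a component with a node either keeps the node or becomes an essential circle. Since $O\neq I$, it follows that $O$ is empty. $\square$
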